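\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theor}{Theorem}[section]
\newtheorem{defin}{Definition}[section]
\newtheorem{corol}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\Poset}{{\mathbb P}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\non}{\operatorname{non}}
\newcommand{\cat}{{}^\frown}
\newcommand{\rest}{\mathbin{\restriction}}

\title{Keeping the Borel Conjecture with a Long Scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
The Borel Conjecture implies that ${\mathfrak b}>\aleph_1$, and its known
models satisfy ${\mathfrak b}={\mathfrak d}=\aleph_2$. It will be proved that
the conjecture is consistent with ${\mathfrak b}={\mathfrak d}=\mu$ for an
arbitrarily large regular cardinal $\mu$. The model is obtained from a model
of the Continuum Hypothesis by a cardinal preserving partial order which has
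the Laver property and adds a scale of length $\mu$. In particular,
${\mathfrak b}$ can be arbitrarily large while
$\cov({\mathcal M})=\cov({\mathcal N})=\aleph_1$.
\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the problem of adding a scale of length greater
than $\omega_2$ while keeping every new real inside a very small set from the
ground model. The usual countable support iterations cannot pass $\omega_2$,
and finite support iterations add Cohen reals. A partial order which solves
the problem is provided by Theorem~\ref{scale}, and Theorem~\ref{borel} shows
that it forces the Borel Conjecture. Earlier work on that conjecture is
discussed in the last section.

The method resembles that of Stepr\={a}ns \cite{step}. In order to put a new real
into a smooth set from the ground model, he uses compactness to select a
limiting direction in which the real moves when the generic filter is varied.
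He then builds a fusion sequence in which every splitting follows the selected
tangent. Two analogous steps will be taken here, with a space of ultrafilters
in place of the space of directions.

\begin{defin}
A partial order has the Laver property if there is $H:\omega\to\omega$ such
that, whenever $g:\omega\to\omega$ in the extension is bounded by a ground
model function, there is a ground model sequence of sets $S_l$ with
$|S_l|\leq H(l)$ and $g(l)\in S_l$ for all $l$.
\end{defin}

By applying this to long initial segments of a real it can be seen that every
new member of $2^\omega$ lies in a closed null set coded in the ground model.
Thus neither Cohen nor random reals are added. Unexplained notation and
standard facts can be found in \cite{ba.ju}. By convention,
$\max\emptyset=-1$.

\begin{defin}
A set $R\subseteq[\omega]^{<\omega}$ will be called recurrent if every
infinite subset of $\omega$ has infinitely many initial segments in $R$. If
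$y$ is finite, a front above $y$ is a set $Q$ of finite, proper end extensions
of $y$ such that every infinite end extension of $y$ has exactly one initial
segment in $Q$.
\end{defin}

Fronts go back to Nash-Williams \cite{nw}. Notice that a recurrent set
contains a front above any $y$, and that the initial segments of the members
of a front form a well founded tree.

From now on $\lambda$ is an ordinal of uncountable cofinality. For each
$\delta<\lambda$ of cofinality $\omega$ fix a strictly increasing cofinal map
$C_\delta:\omega\to\delta$. If $A\subseteq\lambda$ then $L(A)$ denotes the set
consisting of $0$ and the limit points of $A$.

\begin{lemma}\label{closure}
Every countable subset of $\lambda$ is contained in a countable closed set
$A\subseteq\lambda$ which contains $0$ and, for each of its limit points
$\delta$, contains all but finitely many values of $C_\delta$.
\end{lemma}
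\begin{proof}
Let $B=\{b_i\}_{i\in\omega}$ be the closure of the given set together with
$0$, and list the limit points of $B$ without repetition as
$\delta_0,\delta_1,\dots$. For each $i$ add to $B$ the values of
$C_{\delta_i}$ which exceed all $b_j<\delta_i$ with $j\leq i$. It suffices to
show that no new limit point $\eta$ is created. Given such an $\eta$, let
$b=\min(B\setminus\eta)$. If $i$ is large and $\delta_i>b$ then the points
added for $\delta_i$ are above $b$. Hence only finitely many $i$ contribute
points between $\max(B\cap\eta)$ and $\eta$, and each of these contributes
finitely many.
\end{proof}

\section{Building a long scale from countable pieces}

The partial order will add sets $x_\alpha\subseteq\omega$ for
$\alpha<\lambda$. A condition gives initial segments of countably many of
them, together with rules for continuing. As in \cite{fu.sh.so}, an extension
may introduce infinitely many new coordinates but lengthens only finitely many
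of the old initial segments.

\begin{defin}
The set $\Poset_\lambda$ consists of all $p=(A,s,R,W)$ such that
\begin{enumerate}
\item $A$ is a countable closed subset of $\lambda$ containing $0$; its
largest element is denoted by $\tau$
\item $s_\alpha\in[\omega]^{<\omega}$ and $R_\alpha$ is recurrent for each
$\alpha\in A$
\item $W_\alpha$ is an infinite subset of $\omega$ for each $\alpha\in L(A)$
\item if $\delta$ is a limit point of $A$ and $k\in W_\delta$ then
$C_\delta(k)\in A$.
\end{enumerate}
\end{defin}

Superscripts will be used when more than one condition is involved. The rules
concern finite sequences of symbols of two kinds: {\em openings} $[\alpha,k]$
and {\em marks} $(\alpha,n)$. The second entry of a symbol is its {\em
number}, and $n(v)$ is the number of the last symbol of the sequence $v$.
Openings and marks of $0$ will be called {\em choices}.

\begin{defin}
Given $p$, the $\alpha$-steps are defined by induction on $\alpha\in A$. A
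$0$-step is a single mark $(0,n)$ with $n\in W_0$. If $\alpha$ is a limit
point of $A$ then an $\alpha$-step is a sequence
$$[\alpha,k]\cat v_1\cat\cdots\cat v_r\cat(\alpha,n(v_r))$$
where $k\in W_\alpha$, $r\geq1$ and each $v_i$ is a $\gamma$-step for
$\gamma=C_\alpha(k)$. If $\alpha>0$ is isolated in $A$ then the opening is
omitted and $\gamma$ is the predecessor of $\alpha$ in $A$. In both cases
$v_1,\dots,v_r$ is called the run of the step.

A position of $p$ is an initial segment $u$ of a concatenation of $\tau$-steps
such that, letting
$t_\alpha(u)=s_\alpha\cup\{n:(\alpha,n)\mbox{ occurs in }u\}$,
\begin{enumerate}
\item the numbers of the choices in $u$ are strictly increasing
\item $n>\max s_\alpha$ for every mark $(\alpha,n)$ in $u$
\item if an initial segment $v$ of $u$ ends with $(\gamma,n)$ and the next
symbol of $u$ is a mark with the same number, then $t_\gamma(v)\in R_\gamma$.
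\end{enumerate}
A play is a position which is a concatenation, possibly empty, of
$\tau$-steps. A play $w$ is finished if it is not empty and
$t_\tau(w)\in R_\tau$.
\end{defin}

In other words, $\alpha$ obtains its next integer by calling on some smaller
$\gamma$ repeatedly. It may accept the integer just produced by $\gamma$ only
if $t_\gamma$ is then in $R_\gamma$, and it is never obliged to accept. The
steps in progress at any moment are nested and belong to a finite decreasing
sequence of ordinals. A position after which a new $\alpha$-step may begin
will be called {\em $\alpha$-ready}. Every position ending with a mark of
$\alpha$ is $\alpha$-ready. Four simple facts will be used often.
\begin{itemize}
\item[(F1)] Only finitely many positions have all their numbers below a given
bound.
\item[(F2)] An $\alpha$-step can be appended to any $\alpha$-ready position,
with each choice as large as desired. This follows by induction on $\alpha$
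from the recurrence of the sets $R_\gamma$. Hence every position extends to a
play. If the openings are large enough, a $\tau$-step contains an
$\alpha$-step for any prescribed $\alpha\in A$.
\item[(F3)] If $u$ ends with a mark of $\beta$ and $\alpha<\beta$ then
$t_\alpha(u)\in R_\alpha\cup\{s_\alpha\}$, because all runs of $\alpha$-steps
have ended.
\item[(F4)] An $\alpha$-step is determined by its set of marks. Indeed,
$\gamma$ is the largest ordinal below $\alpha$ having a mark, and this
determines the opening. The marks of $\gamma$ then show which marks belong to
each $v_i$, and induction applies.
\end{itemize}

\begin{defin}\label{order}
Let $E^q_\alpha$ be the set of proper end extensions of $s^q_\alpha$ by
finitely many members of $W^q_0$. If $u$ is a play of $p$, say that $q$
extends $p$ via $u$ provided that
\begin{enumerate}
\item $A^p\subseteq A^q$ and $s^q_\alpha=t_\alpha(u)$ for $\alpha\in A^p$
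\item $R^q_\alpha\cap E^q_\alpha\subseteq R^p_\alpha$ for $\alpha\in A^p$
\item if $\alpha\in L(A^p)$ then $W^q_\alpha\subseteq W^p_\alpha$ and
$\min W^q_\alpha$ exceeds all numbers in $u$
\item if $\delta\in L(A^q)\setminus L(A^p)$ and $k\in W^q_\delta$ then
$C_\delta(k)\geq\max(A^p\cap\delta)$.
\end{enumerate}
Define $q\leq p$ to mean that $q$ extends $p$ via some play.
\end{defin}

\begin{lemma}\label{project}
Suppose that $q$ extends $p$ via $u$, and that $v$ is a non-empty position of
$q$ which is a play or ends with a mark of some $\beta>\tau^p$. Let $v|p$ be
obtained by deleting the marks of ordinals outside $A^p$ and the openings of
ordinals outside $L(A^p)$. Then $u\cat(v|p)$ is a play of $p$ with last number
$n(v)$. If $v$ ends with a mark of some $\beta>\tau^p$ then this play is
finished.
\end{lemma}
\begin{proof}
For $\alpha\in A^q$ let $\bar\alpha=\max(A^p\cap(\alpha+1))$. It will be shown
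by induction that the deletion turns an $\alpha$-step occurring in $v$ into a
non-empty sequence of $\bar\alpha$-steps which obey the rules of $p$ and have
the same last number. Moreover, there is just one such step if
$\alpha\in A^p$, and otherwise $t_{\bar\alpha}\in R^p_{\bar\alpha}$ at the
end.

The case $\alpha=0$ is clear, so let the run of the step consist of
$\gamma$-steps. If $\alpha$ is a limit point of $A^p$ then $\gamma\in A^p$ and
clauses (2) and (3) of Definition~\ref{order} apply. Otherwise
$\bar\gamma=\max(A^p\cap\alpha)$, by clause (4) or because $\gamma$ is the
predecessor of $\alpha$ in $A^q$. At the end of the run
$t_{\bar\gamma}\in R^p_{\bar\gamma}$. This follows from clause (2) if
$\gamma\in A^p$ and from the induction hypothesis if not. The assertion for
$\alpha$ follows, whether or not $\alpha\in A^p$.

Finally, if $v$ ends with a mark of $\beta>\tau^p$ then it is made up of
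openings which are deleted and of $\alpha$-steps with $\alpha\geq\beta$.
\end{proof}

It follows that $\leq$ is transitive. If $w$ is a play of $p$, let $p_w$ be
obtained by replacing each $s_\alpha$ with $t_\alpha(w)$ and removing from
each $W_\alpha$ the integers up to $n(w)$. Then $p_w$ extends $p$ via $w$, and
any condition extending $p$ via a play which begins with $w$ is below $p_w$.

Call $q$ a {\em pure} extension of $p$ if it extends $p$ via the empty play
and $R^q_\alpha\subseteq R^p_\alpha$ for $\alpha\in A^p$. Any extension via
the empty play is equivalent to a pure one, since $R^q_\alpha$ may be replaced
by the recurrent set
$(R^q_\alpha\cap E^q_\alpha)\cup(R^p_\alpha\setminus E^q_\alpha)$. Any single
ordinal can be added to $A^p$ by a pure extension. Adding an ordinal above
$\tau^p$ and applying (F2) and Lemma~\ref{project} yields one more fact.
\begin{itemize}
\item[(F5)] For each $k$, the conditions extending $p$ via a finished play $w$
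with $n(w)>k$ are dense below $p$.
\end{itemize}

If $G$ is generic, let $x_\alpha$ be the union of the sets $s^p_\alpha$ for
$p\in G$. If $r\in G$ extends $p$ via $w$ and $\alpha\in A^p$ then $x_\alpha$
agrees with $t_\alpha(w)$ up to and including $n(w)$. By (F2) the sets
$x_\alpha$ are infinite. They are distinct, because the integer produced by an
$\alpha$-step which is not the last of its run is given to no larger ordinal.

\begin{lemma}\label{cc}
If the Continuum Hypothesis holds then $\Poset_\lambda$ has the
$\aleph_2$-chain condition.
\end{lemma}
\begin{proof}
By the $\Delta$-system lemma, among any $\aleph_2$ conditions there are two,
$p$ and $p'$, whose $s$, $R$ and $W$ agree wherever both are defined. The set
$A^p\cup A^{p'}$ is closed and $L(A^p\cup A^{p'})=L(A^p)\cup L(A^{p'})$. Take
the union of the two conditions. For each $\delta$ which is a limit point of
only one of the two sets, remove finitely many integers from $W_\delta$ so as
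to satisfy clause (4) with respect to the other. The result extends both
conditions.
\end{proof}

\begin{lemma}\label{complete}
If $\beta<\lambda$ has uncountable cofinality then $\Poset_\beta$ is a
complete suborder of $\Poset_\lambda$.
\end{lemma}
\begin{proof}
If $q$ extends two members of $\Poset_\beta$ then so does its restriction to
$\beta$. It remains to find, for a given $q$ with $\tau^q\geq\beta$, some
$r\in\Poset_\beta$ all of whose extensions in $\Poset_\beta$ are compatible
with $q$. It may be assumed that $C_\delta(k)\geq\beta$ whenever
$\delta>\beta$ and $k\in W^q_\delta$. Let $u$ be a
$\max(A^q\cap\beta)$-ready position consisting only of openings. Let $r$ be
the restriction of $q$ to $\beta$, with its sets $W_\alpha$ trimmed to lie
above the numbers in $u$.

Suppose that $r'\in\Poset_\beta$ extends $r$ via $v$. Let $q'$ agree with $r'$
below $\beta$ and with $q$ elsewhere, so that $q'\leq r'$. Let $q^*$ be $q$
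with $s_\alpha$ replaced by $s^{r'}_\alpha$ for $\alpha\in A^q\cap\beta$. Then
$q'$ extends $q^*$ via the empty play. Continue $u$ to a non-empty play $w$ of
$q'$, using numbers above those in $v$. By Lemma~\ref{project}, $w|q^*$ is a
play of $q^*$, and it has the form $u\cat w'$. Therefore $u\cat v\cat w'$ is a
play of $q$, and $q'_w$ extends $q$ via this play.
\end{proof}

For such $\beta$ the filter $G\cap\Poset_\beta$ will be denoted by $G_\beta$.

\section{The fusion}

The next argument follows the familiar pattern for Mathias forcing
\cite{baum}.

\begin{lemma}\label{read}
Let $N\prec H(\theta)$ be countable, where $\theta$ is large, and suppose that
$p$ and $\Poset_\lambda$ belong to $N$. Then there is $q\leq p$ such that for
each dense open $D\in N$ there is an integer $k$ with the following property:
if some $r\in D$ extends $q$ via $w$ and $n(w)\geq k$ then $q_w$ is below a
member of $D\cap N$.
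\end{lemma}
\begin{proof}
Let $A\supseteq N\cap\lambda$ be given by Lemma~\ref{closure}, and note that
its largest element $\tau$ is not in $N$. Let $\{\delta_i\}_{i\in\omega}$ list
$L(A)$ with each member occurring infinitely often, and let
$\{D_l\}_{l\in\omega}$ list the dense open sets in $N$. If $e$ is a finite
subset of $A^{p'}\times\omega$, let $p'[e]$ be the result of replacing each
$s_\alpha$ in $p'$ by $s_\alpha\cup\{n:(\alpha,n)\in e\}$. If $p''$ is a pure
extension of $p'$ then $p''[e]$ is a pure extension of $p'[e]$, and every pure
extension of $p'[e]$ arises in this way.

Integers $k_0<k_1<\cdots$ and conditions $p_i\in N$ will be constructed so
that $p_0=p$ and $p_{i+1}$ is a pure extension of $p_i$. Write $A_i$ for
$A^{p_i}$. If $\delta_i\in L(A_i)$ choose $k_i\in W^{p_i}_{\delta_i}$.
Otherwise choose $k_i$ so that $C_{\delta_i}(k_i)$ belongs to $A$ and is at
least $\max(A_i\cap\delta_i)$. Let $F_i$ be the set of ordinals which can be
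reached from $\tau$ by passing from an isolated point of $A$ to its
predecessor, or from a limit point $\delta_j$ with $j\leq i$ to
$C_{\delta_j}(k_j)$. This set is finite by K\"onig's Lemma. Add $F_i\cap N$ to
$A_i$. Then consider in turn the finitely many pairs $(e,l)$ with
$e\subseteq(F_i\cap N)\times\{k_0,\dots,k_i\}$ and $l\leq i$. If the current
condition $p'$ has a pure extension $p''$ with $p''[e]\in D_l$, replace it by
such an extension belonging to $N$. Let $p_{i+1}$ be the final condition.

Let $A^q=A$ and $W^q_\alpha=\{k_i:\delta_i=\alpha\}$. Let $s^q_\alpha$ be the
common value of the $s^{p_i}_\alpha$, or $\emptyset$ if $\alpha$ is in no
$A_i$. Put into $R^q_\alpha$ all sets which are not proper end extensions of
$s^q_\alpha$. For a proper end extension $y$ proceed by induction on $|y|$.
Let $y^-$ be the longest proper initial segment of $y$ already in
$R^q_\alpha$, and put $y$ into $R^q_\alpha$ unless
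$$\min(y\setminus y^-)=k_i,\qquad\alpha\in A_i\qquad\mbox{and}\qquad
y\notin R^{p_i}_\alpha$$
for some $i$. Since each $R^{p_i}_\alpha$ is recurrent, so is $R^q_\alpha$. It
is immediate that $q\leq p$.

Now let $w$ be a play of $q$ with $n(w)=k_i$, and let $e$ be the set of its
marks with first entry in $N$. Then $q_w$ extends $p_{i+1}[e]$ via the empty
play. Clause (1) is clear, and clauses (3) and (4) hold by the choice of the
$k_j$ for $j>i$. For clause (2), let $\alpha\in A_{i+1}$ and
$y\in R^q_\alpha\cap E^{q_w}_\alpha$. By (F3), $t_\alpha(w)\subseteq y^-$.
Hence $\min(y\setminus y^-)=k_j$ for some $j>i$, and
$y\in R^{p_j}_\alpha\subseteq R^{p_{i+1}}_\alpha$.

If $l\leq i$ and $r\in D_l$ extends $q$ via $w$, then $r$ is equivalent to a
pure extension of the condition $p'[e]$ examined for the pair $(e,l)$. By
elementarity an extension was chosen at that point. Therefore
$q_w\leq p_{i+1}[e]\in D_l\cap N$.
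\end{proof}

A condition $q$ as in Lemma~\ref{read} will be said to {\em read} $N$. By (F5)
it is $N$-generic.

\begin{corol}\label{proper}
$\Poset_\lambda$ is proper.
\end{corol}

\section{The tangents}

The proof of Lemma~\ref{cc} depends on the fact that $R_\alpha$ inspects only
$x_\alpha$. The difficulty now is to control a name, which may depend on all
coordinates, using rules of this restricted form.

Fix $p=(A,s,R,W)$ and, for each $\alpha\in L(A)$, a non-principal ultrafilter
${\mathcal U}_\alpha$ on $W_\alpha$. Let $X_\alpha$ be the set of
$\alpha$-ready positions, and let $Y_\alpha\subseteq X_\alpha$ be the set of
positions ending with a mark of $\alpha$. By (F1) each of the sets
$Y_\alpha(y)=\{u\in Y_\alpha:t_\alpha(u)=y\}$ is finite.

An {\em $\alpha$-field} is a function from $X_\alpha$ or $Y_\alpha$ into the
compact space of ultrafilters on $Y_\alpha$. If $\sigma$ is a field, $\rho$ is
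a field and $P$ is a function from $Y_\alpha$ into a finite set, define
$$(\sigma\rho)(u)=\lim_{v\to\sigma(u)}\rho(v),\qquad
(\sigma P)(u)=\lim_{v\to\sigma(u)}P(v).$$
These operations are associative, and $\sigma\mapsto\sigma\rho$ is continuous
in the product topology.

Suppose that $T$ is a field such that each $T(u)$ concentrates on extensions
of $u$ by a single $\alpha$-step, and that $Q$ is a front above $y$. The
result of repeating $T$ until $Q$ is reached will be denoted by $T^Q$.
Precisely, for $v\in Y_\alpha$ such that $t_\alpha(v)$ end extends $y$ and is
an initial segment of a member of $Q$, define by well founded recursion
$$T^Q(v)=\left\{\begin{array}{ll}
v&\mbox{if }t_\alpha(v)\in Q\\
\lim_{v'\to T(v)}T^Q(v')&\mbox{otherwise.}
\end{array}\right.$$

The tangents will be selected with the help of the Ellis--Numakura Lemma
\cite[Theorem 2.5]{hi.st}: a non-empty compact Hausdorff semigroup in which
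all maps $\sigma\mapsto\sigma\rho$ are continuous contains an idempotent.
Idempotents play the same part here as in the Galvin--Glazer proof of
Hindman's Theorem.

\begin{lemma}\label{tangent}
For $\alpha\in A$ there are $\alpha$-fields $T_\alpha$ on $X_\alpha$ and
$\rho_\alpha$ on $Y_\alpha$, and ultrafilters ${\mathcal D}_{\alpha,y}$ on the
set of fronts above $y$ contained in $R_\alpha$, such that
\begin{enumerate}
\item $T_0(u)=\lim_{n\to{\mathcal U}_0}u\cat(0,n)$
\item if $\alpha$ is a limit point of $A$ then, writing $\gamma$ for
$C_\alpha(k)$,
$$T_\alpha(u)=\lim_{k\to{\mathcal U}_\alpha}\
\lim_{v\to(T_\gamma\rho_\gamma)(u\cat[\alpha,k])}v\cat(\alpha,n(v));$$
if $\alpha>0$ is isolated then the same holds with $\gamma$ its predecessor
and with the opening and the first limit omitted
\item $\rho_\alpha(u)=\lim_{Q\to{\mathcal D}_{\alpha,y}}T_\alpha^Q(u)$ for
every $u\in Y_\alpha(y)$
\item $\rho_\alpha T_\alpha\rho_\alpha=\rho_\alpha$.
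\end{enumerate}
\end{lemma}
\begin{proof}
Proceed by induction on $\alpha$, defining $T=T_\alpha$ by (1) or (2). The
inner ultrafilter in (2) concentrates on positions $v$ with
$t_\gamma(v)\in R_\gamma$ and with $n(v)$ above any given bound. So $T(u)$
does concentrate on positions extending $u$ by one $\alpha$-step.

Let $\mathcal S$ be the set of fields $\sigma$ on $Y_\alpha$ such that, for
each $y$, the restriction $\sigma\rest Y_\alpha(y)$ is in the closure of
$$\{T^Q\rest Y_\alpha(y):Q\mbox{ is a front above }y\}.$$
Define ${\mathcal S}'\subseteq{\mathcal S}$ in the same way using only fronts
contained in $R_\alpha$. Both sets are compact and non-empty. The front of all
one point end extensions shows that $T\rest Y_\alpha\in{\mathcal S}$.

It will be checked that ${\mathcal S}{\mathcal S}'\subseteq{\mathcal S}'$. Let
$\sigma\in{\mathcal S}$ and $\rho\in{\mathcal S}'$, and fix $y$. By continuity
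it may be assumed that $\sigma$ agrees with some $T^Q$ on $Y_\alpha(y)$. Let
$B_u\in(\sigma\rho)(u)$ be given for each $u\in Y_\alpha(y)$. For $z\in Q$ the
sets $Y_\alpha(y)$ and $Y_\alpha(z)$ are finite, so there is a front
$Q_z\subseteq R_\alpha$ above $z$ such that $B_u\in\rho(v)$ implies
$B_u\in T^{Q_z}(v)$ for all $u\in Y_\alpha(y)$ and $v\in Y_\alpha(z)$. Then
$Q'=\bigcup_{z\in Q}Q_z$ is a front above $y$ contained in $R_\alpha$, and
$$B_u\in\lim_{v\to T^Q(u)}T^{Q_{t_\alpha(v)}}(v)=T^{Q'}(u)$$
for each $u\in Y_\alpha(y)$, as required.

Consequently $\{\sigma T:\sigma\in{\mathcal S}'\}$ is a compact semigroup. Let
$\sigma T$ be an idempotent in it and put $\rho_\alpha=\sigma T\sigma$. Then
$\rho_\alpha T\rho_\alpha=(\sigma T)^3\sigma=\rho_\alpha$. Since
$\rho_\alpha\in{\mathcal S}'$, there are ultrafilters
${\mathcal D}_{\alpha,y}$ satisfying (3).
\end{proof}

If $w$ is a play then $w\rest k$ will denote its longest initial segment all
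of whose numbers are at most $k$.

\begin{lemma}\label{follow}
For $l\in\omega$ let $\chi_l$ be a function with finite range defined on the
plays of $p$. Then there is $q$ extending $p$ via the empty play, with
$A^q=A$, such that the following hold for
$K=\bigcup_{\alpha\in L(A)}W^q_\alpha$.
\begin{enumerate}
\item The run of any step in a play of $q$ has at least two steps.
\item If $k\in K$, $l\leq k$ and $u$ is a position of $q$, then $\chi_l$ takes
at most $2^{j(u)}$ values on the finished plays $w\neq u$ of $q$ such that
$w\rest k=u$. Here $j(u)$ is the number of $\alpha\in A$ such that
$t_\alpha(u)\notin R^q_\alpha\cup\{s_\alpha\}$.
\end{enumerate}
In particular, if $u$ is a finished play of $q$ and $l\leq n(u)$ then $\chi_l$
is constant on the finished plays of $q$ which properly extend $u$.
\end{lemma}
\begin{proof}
In this proof a play is itself regarded as a run of $\tau$-steps. A {\em unit}
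consists of one $\gamma$-step, then the selection of a front
$Q\subseteq R_\gamma$ above the current value of $t_\gamma$, and then further
$\gamma$-steps until $t_\gamma\in Q$. An {\em annotated} play is a play of $p$
in which every run is divided into units and the fronts are recorded. Its
initial segments are annotated positions.

Fix $l$ for the moment. Each $\gamma$-step and each run of $\gamma$-steps in
an annotated play will be assigned a {\em payoff}, which is a function from
$Y_\gamma$ to the subsets of the range of $\chi_l$. The assignment is made
from the outside inwards.
\begin{itemize}
\item The outermost run has payoff $v\mapsto\{\chi_l(v)\}$.
\item Suppose that a run of $\gamma$-steps has payoff $P$, and let
$P^+(v)=P(v)\cup(T_\gamma\rho_\gamma P)(v)$. The first step of each unit has
payoff $\rho_\gamma P$. The other steps of a unit with front $Q$ have payoff
$T^Q_\gamma P^+$.
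\item If an $\alpha$-step has payoff $P$ then its run has payoff
$v\mapsto P(v\cat(\alpha,n(v)))$.
\end{itemize}
Where one of these expressions is undefined it is taken to be $\emptyset$.
Limits commute with finite unions, so Lemma~\ref{tangent}(4) yields
\begin{equation}\label{absorb}
\rho_\gamma P^+=\rho_\gamma P.
\end{equation}

A {\em value} is now carried along the play. When a $\gamma$-step with payoff
$P$ begins at $u$ the value is $(T_\gamma P)(u)$, and when that step ends at
$v$ the value is $P(v)$. By Lemma~\ref{tangent}(1), (2) and the recursive
definition of $T^Q_\gamma$, these prescriptions agree whenever two of them
apply at the same moment, apart from the following changes.
\begin{itemize}
\item When a choice $[\alpha,k]$ or $(0,n)$ is made, the old value is the
limit of the possible new values along ${\mathcal U}_\alpha$ or
${\mathcal U}_0$ respectively.
\item When a front is selected at $v\in Y_\gamma(y)$ in a run with payoff $P$,
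the value changes from $(\rho_\gamma P)(v)$ to $(T^Q_\gamma P^+)(v)$. By
(\ref{absorb}) and Lemma~\ref{tangent}(3), the old value is the limit of the
possible new values along ${\mathcal D}_{\gamma,y}$.
\item When a unit of that run ends at $v$, the value is $P^+(v)$. It passes to
the subset $P(v)$ if the run ends, and to the subset
$(T_\gamma\rho_\gamma P)(v)$ if another unit begins.
\end{itemize}
There are only finitely many possible values. So, in the first two cases, the
value is unchanged for almost all alternatives in the sense of the relevant
ultrafilter. Notice also that the value just before a choice or a selection
depends only on the annotated position reached so far.

Let $\{\delta_i\}_{i\in\omega}$ list $L(A)$ with infinite repetition. Integers
$k_0<k_1<\cdots$ with $k_i\in W_{\delta_i}$, and fronts
$Q_{\gamma,y}\subseteq R_\gamma$ above $y$, will be chosen by induction. Call
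an annotated position {\em relevant} if its numbers are among those chosen so
far and each front selected at a member of $Y_\gamma(y)$ is $Q_{\gamma,y}$. By
(F1) there are only finitely many relevant positions at each stage.

First choose $k_i$ so that, at every relevant position where the next choice
belongs to $\delta_i$, using the number $k_i$ leaves the value unchanged for
all $l\leq k_{i-1}$. (There is no such requirement on $k_0$.) Next consider
the relevant positions with last number $k_i$ at which a front is about to be
selected. Their earlier fronts were selected at smaller numbers, because the
selection of a front is always followed by a choice. For each pair
$(\gamma,y)$ which occurs, choose one front $Q_{\gamma,y}$ which leaves the
value unchanged at all of these positions in $Y_\gamma(y)$, for all
$l\leq k_i$. This is possible since ${\mathcal D}_{\gamma,y}$ depends only on
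$\gamma$ and $y$. As $\max y=k_i$, no pair is treated twice. At the end, let
the remaining $Q_{\gamma,y}$ be arbitrary fronts above $y$ contained in
$R_\gamma$.

Let $W^q_\alpha=\{k_i:\delta_i=\alpha\}$. Let $R^q_\gamma$ be the least set
which contains all sets not end extending $s_\gamma$ and which includes
$Q_{\gamma,y\cup\{n\}}$ whenever $n>\max y$ and $y$ is either $s_\gamma$ or an
end extension of $s_\gamma$ belonging to $R^q_\gamma$. This set is recurrent,
and $q$ extends $p$ via the empty play. In a finished play of $q$, each run of
$\gamma$-steps begins with $t_\gamma\in R^q_\gamma\cup\{s_\gamma\}$ and ends
with $t_\gamma\in R^q_\gamma$. Hence the fronts $Q_{\gamma,y}$ divide it into
units, and this proves (1).

To prove (2), annotate $u$ in this way, including any front selected at its
end, and let $S$ be the value just before the next choice. If $w\rest k=u$
then no later choice or selection in $w$ changes the value. The value can
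therefore only decrease, and it ends as $\{\chi_l(w)\}$. Thus
$\chi_l(w)\in S$.

To estimate $|S|$, follow the steps in progress from the outside inwards. The
outermost payoff takes values of size $1$. If the payoff of a run takes values
of size at most $c$, then so does the payoff of the first step of any unit.
The payoff of any other step takes values of size at most $2c$, and while such
a $\gamma$-step is in progress
$t_\gamma\notin R^q_\gamma\cup\{s_\gamma\}$. Hence $|S|\leq2^{j(u)}$. The last
assertion of the lemma follows because, by (F3), $j(u)=0$ for a finished play.
\end{proof}

\begin{corol}\label{laver}
$\Poset_\lambda$ has the Laver property.
\end{corol}
\begin{proof}
Let $g$ be a name for a function bounded by a given ground model function, and
let $p$ read a model containing $g$. Let $\chi_l(w)$ be the value of $g(l)$
decided by $p_w$, or $*$ if there is none. Apply Lemma~\ref{follow} to obtain
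$q$ and $K=\{k_0<k_1<\cdots\}$. Let $S_l$ be the set of values of $\chi_l$ on
the finished plays $w$ of $q$ with $n(w)>k_l$. By (F5) and Lemma~\ref{read},
$q$ forces that $g(l)\in S_l$.

It remains to count the positions $u=w\rest k_l$. Such a position is
determined by how many of its symbols carry each of the numbers
$k_0,\dots,k_l$. If $r$ consecutive marks carry the same number then, by
Lemma~\ref{follow}(1), the step ended by the last of them contains at least
$r$ marks of $0$. Hence $r\leq l+1$. It follows that there are at most
$(l+2)^{l+1}$ such positions and that each has $j(u)\leq(l+1)^2$. Therefore
$|S_l|\leq(l+2)^{l+1}2^{(l+1)^2}$.
\end{proof}

\begin{corol}\label{diagonal}
Suppose that $\beta<\lambda$ has uncountable cofinality and
$\{B_l\}_{l\in\omega}\in V[G_\beta]$ is a sequence of subsets of $\omega$.
Then, for all but finitely many $m\in x_\beta$ and all $l\leq m$, the set
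$x_\beta\setminus(m+1)$ is contained in $B_l$ or disjoint from it.
\end{corol}
\begin{proof}
Working in $\Poset_\beta$, let $p$ read a model containing a name for the
sequence. Let $\chi_n(w)$ be the value of $\{B_l\cap(n+1)\}_{l\leq n}$ decided
by $p_w$, or $*$ if there is none. Apply Lemma~\ref{follow} to obtain $q$. If
$u$ is a finished play of $q$ then $\chi_{n(u)}$ is constant on the finished
plays of $q$ properly extending $u$. By (F5) and Lemma~\ref{read}, applied
below $q_u$, the constant is not $*$. For $l\leq n(u)$ let $\chi'_l(u)\in2$
record whether this constant puts $n(u)$ into $B_l$. In all other cases let
$\chi'_l(u)=0$. Apply Lemma~\ref{follow} to $q$ and the $\chi'_l$ to obtain
$q'$. By density it may be assumed that $q'\in G_\beta$.

Let $r\in G$ extend $q'$ and have $\beta\in A^r$. Suppose that $m<n_1<n_2<n_3$
belong to $x_\beta\setminus s^r_\beta$. Some member of $G$ extends $r$ via a
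play containing the four corresponding marks of $\beta$. Lemma~\ref{project}
then yields finished plays $u\subset u_1\subset u_2\subset u_3$ of $q'$ with
last numbers $m$, $n_1$, $n_2$ and $n_3$ such that $p_{u_3}\in G$. Hence, for
$l\leq m$ and $i\in\{1,2\}$, the value $\chi'_l(u_i)$ correctly records
whether $n_i\in B_l$. By the choice of $q'$, $\chi'_l(u_1)=\chi'_l(u_2)$.
\end{proof}

\begin{theor}\label{scale}
Assume the Continuum Hypothesis. Let $\mu\geq\aleph_2$ be regular, let
$\nu\geq\mu$ satisfy $\nu^{\aleph_0}=\nu$, and let $\lambda$ be the ordinal
sum $\nu+\mu$. Then $\Poset_\lambda$ is proper, preserves all cofinalities,
has the Laver property and forces
$$\cov({\mathcal M})=\cov({\mathcal N})=\aleph_1,\qquad
{\mathfrak b}={\mathfrak s}={\mathfrak d}=\mu,\qquad 2^{\aleph_0}=\nu.$$
\end{theor}
\begin{proof}
The preservation statements follow from Lemma~\ref{cc} and
Corollaries~\ref{proper} and~\ref{laver}. The $\aleph_1$ closed null sets
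coded in $V$ cover $2^\omega$, which gives the two covering numbers. The sets
$x_\alpha$ show that $2^{\aleph_0}\geq\nu$. The reverse inequality holds
because the forcing is proper and $|\Poset_\lambda|^{\aleph_0}=\nu$.

By Lemmas~\ref{cc} and~\ref{complete}, any set of fewer than $\mu$ reals is
contained in $V[G_\beta]$ for some $\beta<\lambda$ of uncountable cofinality.
Corollary~\ref{diagonal}, applied to a constant sequence, shows that no set in
$V[G_\beta]$ splits $x_\beta$. Applied to $B_l=f(l+1)+1$, where
$f\in V[G_\beta]$ is increasing, it shows that the enumeration of $x_\beta$
eventually dominates $f$. Thus $\mathfrak b$ and $\mathfrak s$ are at least
$\mu$, and a cofinal set of such $\beta$ yields a dominating family of size
$\mu$.
\end{proof}

When $\mu=\nu$ this gives the Mathias model configuration of Cicho\'n's
diagram with $\mu$ in place of $\aleph_2$, since
${\mathfrak s}\leq\non({\mathcal N})$.

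\section{Strong measure zero sets}

The Borel Conjecture is the assertion that every set of strong measure zero is
countable. Rothberger \cite{roth} showed that it fails if
${\mathfrak b}=\aleph_1$. Laver \cite{laver} proved it consistent, and it also
holds in the Mathias model \cite{baum}. In these models
$2^{\aleph_0}=\aleph_2$, as it is in the model of \cite{gksw} where the dual
conjecture holds as well. Judah, Shelah and Woodin \cite{jsw} obtained the
conjecture with an arbitrarily large continuum by adding random reals to
Laver's model, but this leaves ${\mathfrak b}={\mathfrak d}=\aleph_2$. No
model of the conjecture with ${\mathfrak d}>\aleph_2$ appears to have been
known. For a survey of problems calling for models with a large continuum see
\cite{brendle}.

As in Laver's proof, a set from an intermediate model will be defeated by the
next generic real. The following lemma supplies the necessary information
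about the rest of the extension.

\begin{lemma}\label{capture}
Suppose that $\beta<\lambda$ has uncountable cofinality and that
$\{\sigma_n\}_{n\in\omega}\in V[G]$, where $\sigma_n\in2^n$. Then there are
functions $Z$ and $h:\omega\to\omega$ in $V[G_\beta]$ such that
$|Z(m,n)|\leq h(m)$ whenever $m<n$, and $\sigma_n\in Z(m,n)$ for all but
finitely many pairs $m<n$ of consecutive members of $x_\beta$.
\end{lemma}
\begin{proof}
Let $p$ read a model containing a name for the sequence, with $\beta\in A^p$.
Let $\chi_n(w)$ be the value of $\sigma_n$ decided by $p_w$, or $*$ if there
is none. Shrink the sets $W_\delta$ for $\delta>\beta$ so that
$C_\delta(k)\geq\beta$ for all $k\in W_\delta$, and then apply
Lemma~\ref{follow} to obtain $q$. It may be assumed that $q\in G$. Every mark
of $0$ in a play of $q$ now lies inside a $\beta$-step.

Work in $V[G_\beta]$, which contains the sequence
$\{x_\alpha\}_{\alpha<\beta}$. For $m<n$ let $U(m,n)$ be the set of positions
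$u\cat v\cat o$ of $q$ such that
\begin{itemize}
\item $u$ is $\beta$-ready and its numbers are less than
$\min(x_0\setminus(m+1))$
\item $v$ is a $\beta$-step with $n(v)=n$
\item $t_\alpha(u\cat v)=s^q_\alpha\cup(x_\alpha\cap(n+1))$ for all
$\alpha\in A^q\cap\beta$
\item $o$ is a sequence, possibly empty, of marks with number $n$.
\end{itemize}
For fixed $m$ there are only finitely many possibilities for $u$, by (F1).
Given $u$ and $n$ there is at most one $v$, by (F4). The marks in $o$ end
steps which are in progress after $u$, so the number of possibilities for $o$
is bounded in terms of $u$. By (F3) no ordinal below $\beta$ contributes to
$j(u\cat v\cat o)$, so this number too is bounded in terms of $u$.

Let $Z(m,n)$ be the set of all $\chi_n(w)$ such that $w$ is a finished play of
$q$, $n(w)>n$ and $w\rest n\in U(m,n)$. If $U(m,n)$ is not empty then
$n\in W^q_0$. So Lemma~\ref{follow}(2) bounds $|Z(m,n)|$ by an integer $h(m)$
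which does not depend on $n$.

Now let $m<n$ be consecutive members of $x_\beta\setminus s^q_\beta$. By (F5)
and Lemma~\ref{read}, some member of $G$ extends $q$ via a finished play $w$
such that $n(w)>n$ and $\chi_n(w)=\sigma_n$. Write $w\rest n=u\cat v\cat o$,
where $v$ is the $\beta$-step ending with $(\beta,n)$. No mark of $0$ occurs
between $(\beta,m)$ and the beginning of $v$. Hence the first mark of $0$ in
$v$ has number $\min(x_0\setminus(m+1))$, and this exceeds all numbers in $u$.
Therefore $w\rest n\in U(m,n)$ and $\sigma_n\in Z(m,n)$.
\end{proof}

\begin{theor}\label{borel}
The Borel Conjecture holds in the model of Theorem~\ref{scale}. Hence,
relative to the consistency of {\rm ZFC}, it is consistent with
${\mathfrak b}$ being arbitrarily large.
\end{theor}
\begin{proof}
It is enough to consider subsets of $2^\omega$ \cite{ba.ju}. Suppose that $X$
has strong measure zero and size $\aleph_1$. Choose $\beta<\lambda$ of
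uncountable cofinality such that $X\subseteq V[G_\beta]$. Partition $x_\beta$
into infinitely many infinite sets and apply the definition of strong measure
zero to each of them. This yields $\sigma_n\in2^n$ such that each $z\in X$
satisfies $z\rest n=\sigma_n$ for infinitely many $n\in x_\beta$. Let $Z$ and
$h$ be given by Lemma~\ref{capture}.

For $z\in X$ let $B^z_m=\{n>m:z\rest n\in Z(m,n)\}$. The sequence
$\{B^z_m\}_{m\in\omega}$ belongs to $V[G_\beta]$. There are infinitely many
$m\in x_\beta$ whose successor in $x_\beta$ lies in $B^z_m$. By
Corollary~\ref{diagonal}, it follows that
$x_\beta\setminus(m+1)\subseteq B^z_m$ for some $m$.

For a given $m$ this inclusion can hold for at most $h(m)$ reals $z$, since
any $h(m)+1$ distinct reals have distinct restrictions to all large
$n\in x_\beta$. Hence $X$ is countable, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ba.ju}
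T.~Bartoszy\'nski and H.~Judah, {\em Set theory: on the structure of the real
line}, A K Peters, 1995.

\bibitem{baum}
J.~E. Baumgartner, {\em Iterated forcing}, Surveys in Set Theory, London Math.
Soc. Lecture Note Ser., vol.~87, Cambridge University Press, 1983, pp.~1--59.

\bibitem{brendle}
J.~Brendle, {\em Some problems in forcing theory: large continuum and
generalized cardinal invariants}, RIMS K\^oky\^uroku {\bf 2042} (2017).

\bibitem{fu.sh.so}
S.~Fuchino, S.~Shelah, and L.~Soukup, {\em Sticks and clubs}, Ann. Pure Appl.
Logic {\bf 90} (1997), 57--77.

\bibitem{gksw}
M.~Goldstern, J.~Kellner, S.~Shelah, and W.~Wohofsky, {\em Borel conjecture
and dual Borel conjecture}, Trans. Amer. Math. Soc. {\bf 366} (2014),
245--307.

\bibitem{hi.st}
N.~Hindman and D.~Strauss, {\em Algebra in the Stone--\v{C}ech
compactification}, de Gruyter, 1998.

\bibitem{jsw}
H.~Judah, S.~Shelah, and W.~H. Woodin, {\em The Borel conjecture}, Ann. Pure
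Appl. Logic {\bf 50} (1990), 255--269.

\bibitem{laver}
R.~Laver, {\em On the consistency of Borel's conjecture}, Acta Math.
{\bf 137} (1976), 151--169.

\bibitem{nw}
C.~St. J.~A. Nash-Williams, {\em On well-quasi-ordering transfinite
sequences}, Proc. Cambridge Philos. Soc. {\bf 61} (1965), 33--39.

\bibitem{roth}
F.~Rothberger, {\em Sur les familles ind\'enombrables de suites de nombres
naturels et les probl\`emes concernant la propri\'et\'e $C$}, Proc. Cambridge
Philos. Soc. {\bf 37} (1941), 109--126.

\bibitem{step}
J.~Stepr\={a}ns, {\em Decomposing with differentiable functions}, arXiv
preprint, January 1995.

\end{thebibliography}
\end{document}
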